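\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Me}{\mathcal{M}_e}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
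\newcommand{\Lip}{\operatorname{Lip}}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\ \hfill QED.\bigskip}

\title[Mixing of Hamiltonian flows on Wasserstein space]{Hamiltonian flows on Wasserstein space and the quasi-ergodic hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37Kxx, 35Q83; Secondary 37J40, 37D40, 49Q22}

\begin{document}

\begin{abstract}
Let $\M$ be the Wasserstein space of probability measures on the phase space of a closed Riemannian manifold of dimension at least two. The Vlasov equation with a smooth pair potential is a Hamiltonian system on $\M$. We prove that its flow is topologically mixing on every energy shell. This holds for every metric of negative curvature and every nondegenerate potential, such as the heat kernel. It also holds on an arbitrary closed manifold for a generic metric and a generic potential. There is no smallness assumption. In particular the generic solution is dense in its energy shell, every continuous first integral is constant on each shell, and no steady state with positive kinetic energy is stable in the Wasserstein metric.
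\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Statistical Mechanics began with the expectation that an isolated system eventually comes close to every state which its energy allows. This is the \textit{quasi-ergodic hypothesis} of Boltzmann and the Ehrenfests: the Hamiltonian flow should have a dense orbit on each connected energy surface. For smooth systems with finitely many degrees of freedom it is a notoriously hard question, cf. \cite{herman}. Transitivity is known to be generic for symplectic diffeomorphisms in the $C^1$ topology \cite{abc}, and large robustly transitive sets can be created by suitable smooth perturbations \cite{np}. Such results do not decide the question for a given system of interacting particles.

The hypothesis was meant for the macroscopic states of a large number of particles. These states are probability measures on the phase space of one particle, and it is natural to compare them in the Wasserstein metric. Ambrosio and Gangbo \cite{ag} introduced Hamiltonian systems on the resulting space $\M$. Gangbo, Kim and Pacini \cite{gkp} constructed the underlying symplectic structure, with the aim of treating smooth densities and Dirac masses within one theory, and raised the question of extending it to manifolds; cf. \cite{dp} for recent work on the calculus in that setting. The basic example of such a system is the Vlasov equation with a smooth pair potential.

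What is known about the long-time behaviour of this equation mostly concerns special solutions. Weak KAM theory produces action-minimizing orbits \cite{gt}. The energy-Casimir method \cite{hmrw} and Landau damping \cite{mv} describe neighbourhoods of certain steady states in topologies much stronger than that of $\M$. Particle approximations of stable states are known to persist for long but finite times \cite{cr}. For other Hamiltonian PDEs one can construct orbits which travel between specially designed states, cf. \textit{e.g.} \cite{ckstt}, while for the three-dimensional Euler equation there are obstructions to mixing in strong topologies \cite{kkp}.

In this paper we prove the quasi-ergodic hypothesis for the Vlasov flow, in a strong form. Let $Q$ be a closed Riemannian manifold of dimension at least two and let $U$ be a smooth symmetric function on $Q\times Q$. Our main result, Theorem \ref{th:main}, states that \textit{the Vlasov flow is topologically mixing on every energy shell}, provided that the pair $(Q,U)$ satisfies one explicit condition. The condition holds if $Q$ has negative curvature and $U$ is nondegenerate, for instance if $U$ is plus or minus the heat kernel. On any $Q$ it holds for an open and dense set of metrics and a generic $U$. Neither the interaction nor the energy is assumed to be small or large.

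In concrete terms, choose two states in the same shell and a tolerance. Then for every sufficiently large $T$ there is a smooth solution which starts within that tolerance of the first state and is within that tolerance of the second at time $T$. The same is true for the system of $N$ identical particles when $N$ is large. It follows that the generic orbit is dense in its shell, that continuous first integrals are constant on shells, and that no steady state with positive kinetic energy is stable in $\M$. To our knowledge these statements were not previously known for any Vlasov equation. The theorem does not cover the flat torus or singular potentials, cf. Section \ref{ss:discussion}.

The proof depends on the fact that $\M$ contains atoms of all sizes. We approximate the two states by $N$ heavy atoms and add one fast atom of very small mass $m$. This changes neither state appreciably. However, the fast atom can be made to follow any succession of closed geodesics in a hyperbolic set, and it then acts on the heavy atoms as a controller of strength $m$.

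The use of a fast hyperbolic motion to push slow variables goes back to Mather's acceleration theorem, cf. \cite{bt}, \cite{dls}. The works closest to our use of it are those of Gelfreich and Turaev \cite{get1}, \cite{get2} and of Br\"annstr\"om and Gelfreich \cite{bg}. The principle that weak controls suffice for a volume-preserving system is due to Lobry \cite{lobry}. Two difficulties are specific to our problem. The controller must be fast, yet its energy must tend to zero with $m$, so one cannot first fix $m$ and then pass to an averaged system. Furthermore all atoms feel the same force field, so control is lost whenever two of them are close in phase space. We show that the set where the averaging errors defeat the controller has volume a small multiple of $m$. An isoperimetric argument then shows that so small a set cannot separate the two states.

The paper is organized as follows. Section \ref{s:flow} introduces the flow, its energy shells and the condition on $(Q,U)$, and verifies that condition in the two cases above. Section \ref{s:discrete} studies discrete measures and quantifies the available control. Section \ref{s:steering} shows that the light atom can make the heavy ones follow certain pseudo-orbits. Section \ref{s:chains} proves that these pseudo-orbits exist. Section \ref{s:mixing} contains the main theorem and its consequences. Appendix \ref{s:review} collects the standard facts on hyperbolic sets and on interpolation which we use.

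\section{The Vlasov flow on $\M$}\label{s:flow}

This section sets up the dynamical system and the hypothesis under which we will study it.

\subsection{The flow}\label{ss:flow}
Let $Q$ be a closed connected smooth Riemannian manifold of dimension $d\geq 2$. We embed it isometrically in some $\R^D$, so that $TQ\subset\R^{2D}$, and write $z=(x,v)$ for the points of $TQ$. The form $\sum dx^i\wedge dv^i$ restricts to the usual symplectic structure on $TQ\simeq T^*Q$. Let $\M$ be the space of probability measures on $TQ$ with finite second moment, endowed with the Wasserstein distance $W_2$. We denote by $\rho_\mu$ the projection of $\mu\in\M$ to $Q$.

Fix a symmetric function $U\in C^\infty(Q\times Q)$. For any distribution $\rho$ on $Q$ set $U\rho(x):=\langle\rho,U(x,\cdot)\rangle$. The \textit{potential energy} and the \textit{Hamiltonian} are
$$\calU(\rho):=\frac12\int_Q U\rho\,d\rho,\qquad \calH(\mu):=\frac12\int_{TQ}|v|^2d\mu+\calU(\rho_\mu).$$
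An external potential $u$ can be included by adding $u(x)+u(y)$ to $U$. The Hamiltonian system defined by $\calH$ is the \textit{Vlasov equation}. By a \textit{solution} we mean a curve $\mu_t$ obtained by pushing $\mu_0$ forward along the flow of
\begin{equation}\label{eq:vlasov}
\dot x=v,\qquad D_tv=-\nabla\psi_t(x),\qquad\mbox{where }\psi_t=U\rho_{\mu_t}.
\end{equation}
Here $D_t$ is the covariant derivative. We call a solution \textit{smooth} if $\mu_0$, and thus each $\mu_t$, has a smooth compactly supported density.

The geodesic vector field is quadratic in $v$, so it is convenient to define the flow on a dense subset of $\M$.

\begin{definition}
Let $\Me$ be the set of $\mu\in\M$ such that $\int e^{k|v|}d\mu<\infty$ for all integers $k\geq0$. We say that $\mu_n\rightarrow\mu$ in $\Me$ if $e^{k|v|}\mu_n\rightarrow e^{k|v|}\mu$ narrowly for each $k$.
\end{definition}

The map $\mu\mapsto(e^{k|v|}\mu)_k$ identifies $\Me$ with a closed subset of a countable product of Polish spaces, so $\Me$ is Polish. Convergence in $\Me$ implies convergence in $W_2$. The following is a variant of Dobrushin's theorem \cite{dobrushin}.

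\begin{prop}\label{pr:flow}
Each $\mu\in\Me$ is the initial value of a unique solution $\Phi_t\mu$, $t\in\R$. This defines a continuous flow on $\Me$ which preserves $\calH$.
\end{prop}

\begin{proof}
Fix $T>0$ and consider the potentials $\psi\in C([-T,T];C^2(Q))$ with $\|\psi_t\|_{C^2}\leq\sup_y\|U(\cdot,y)\|_{C^2}$. Let $(x^\psi_t,v^\psi_t)$ be the trajectory in the potential $\psi$ which starts at $(x,v)$. Its speed is at most $R:=1+|v|+CT$. In $\R^D$ its acceleration is $\mathrm{II}_x(v,v)-\nabla\psi_t(x)$, where $\mathrm{II}$ is the second fundamental form. Gronwall's lemma thus gives
$$R\,|x^\psi_t-x^{\psi'}_t|+|v^\psi_t-v^{\psi'}_t|\leq Ce^{CRT}\Bigl|\int_0^t\|\psi_s-\psi'_s\|_{C^2}\,ds\Bigr|.$$
Set $\Gamma_\mu(\psi)_t:=\int U(\cdot,x^\psi_t)\,d\mu$. Then
$$\|\Gamma_\mu(\psi)_t-\Gamma_\mu(\psi')_t\|_{C^2}\leq C\Bigl(\int e^{CRT}d\mu\Bigr)\Bigl|\int_0^t\|\psi_s-\psi'_s\|_{C^2}\,ds\Bigr|,$$
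so an iterate of $\Gamma_\mu$ is a contraction. This proves existence and uniqueness.

If $\mu_n\rightarrow\mu$ in $\Me$, these estimates are uniform in $n$ and $\Gamma_{\mu_n}(\psi)\rightarrow\Gamma_\mu(\psi)$ for each $\psi$. Hence the fixed points converge, and the trajectories converge locally uniformly. Speeds change by at most $CT$, so $\Phi_{t_n}\mu_n\rightarrow\Phi_t\mu$ in $\Me$ whenever $t_n\rightarrow t$. Conservation of $\calH$ follows by differentiating under the integral sign.
\end{proof}

\subsection{Energy shells}
As in classical Mechanics, a motion of energy $E$ is confined to one component of the region where the potential energy is less than $E$. This region is open in the space of probability measures on $Q$. Its components are open and path connected, because that space has a basis of convex open sets.

\begin{definition}\label{def:shell}
Let $E\in\R$ and let $\calC$ be a connected component of $\{\rho:\calU(\rho)<E\}$. Set
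$$\Sigma^\circ:=\{\mu\in\Me:\ \calH(\mu)=E,\ \rho_\mu\in\calC\}.$$
The closure $\Sigma$ of $\Sigma^\circ$ in $\Me$ is called an \textit{energy shell}.
\end{definition}

\begin{example}\label{e:convex}
If $E>\max\calU$ there is only one shell, and it is the whole level set $\{\calH=E\}\cap\Me$. The same is true for every $E>\min\calU$ if $\calU$ is convex. Indeed the region $\{\calU<E\}$ is then convex. A state at rest with energy $E$ is approximated by mixing it with a small amount of a minimizer of $\calU$ and adding small velocities.
\end{example}

\begin{lemma}\label{l:shell}
(i) Each shell $\Sigma$ is invariant under $\Phi_t$.

(ii) Each $\mu\in\Sigma^\circ$ is a limit in $\Me$ of smooth compactly supported densities belonging to $\Sigma^\circ$. It is also the limit, as $N\rightarrow\infty$, of measures in $\Sigma^\circ$ consisting of $N$ distinct atoms of mass $1/N$.

(iii) Each $\mu\in\M$ with $\calH(\mu)=E$ and $\rho_\mu\in\calC$ is a $W_2$-limit of elements of $\Sigma^\circ$.
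\end{lemma}

\begin{proof}
Let $\mu\in\Sigma^\circ$ and let $I$ be the largest interval around $0$ on which the kinetic energy of $\Phi_t\mu$ is positive. Then $\Phi_t\mu\in\Sigma$ for $t\in\bar I$. At a finite endpoint $t_0$ of $I$ the state is at rest. By uniqueness, $\Phi_{t_0+t}\mu$ is then obtained from $\Phi_{t_0-t}\mu$ by reversing all velocities. Thus, up to this reversal, every point of the orbit occurs for some $t\in\bar I$. The reversal preserves $\Sigma$, so (i) follows by continuity.

For (ii) and (iii), first approximate $\mu$ without regard to the energy: truncate it, then mollify or discretize. The projections of the approximations eventually lie in $\calC$. Since $\mu$ has positive kinetic energy, we can restore the value $E$ by multiplying all velocities by a factor which tends to $1$.
\end{proof}

\subsection{Admissible pairs}
Some hypothesis is clearly needed: if $U=0$, every function $\int f(|v|)\,d\mu$ is conserved. Let $g_s$ be the geodesic flow on the unit tangent bundle $SQ$. Given a closed orbit $\gamma$, let $\rho_\gamma$ be the normalized arclength measure on the corresponding closed geodesic, and set
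$$\phi_\gamma:=U\rho_\gamma.$$
This is the mean potential created by a unit mass which runs along $\gamma$.

\begin{definition}\label{def:admissible}
The pair $(Q,U)$ is \textit{admissible} if $g_s$ has a transitive hyperbolic set $\Lambda$, cf. Section \ref{ss:hyperbolic}, with the following property. The constants and the differences $\phi_\gamma-\phi_{\gamma'}$, for closed orbits $\gamma,\gamma'\subset\Lambda$, span a dense subspace of $C^\infty(Q)$.

The potential $U$ is \textit{nondegenerate} if $\rho=0$ is the only distribution such that $\langle\rho,1\rangle=0$ and $U\rho$ is constant.
\end{definition}

\begin{example}
Let $e_0,e_1,\dots$ be an orthonormal basis of eigenfunctions of the Laplacian, with $e_0$ constant. Any smooth kernel
$$U(x,y)=\sum_k u_k\,e_k(x)e_k(y)+u(x)+u(y)$$
with $u_k\neq0$ for all $k\geq1$ is nondegenerate. This includes the heat kernel, and the Coulomb and Newton kernels regularized by the heat semigroup. In the repulsive case $u_k>0$ the function $\calU$ is convex, so Example \ref{e:convex} applies.
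\end{example}

\begin{prop}\label{pr:negative}
If $Q$ has negative sectional curvature and $U$ is nondegenerate, then $(Q,U)$ is admissible.
\end{prop}

\begin{proof}
The geodesic flow is a transitive Anosov flow, cf. \cite{kh}, so we can take $\Lambda=SQ$. Suppose a distribution $\rho$ annihilates the constants and all $\phi_\gamma-\phi_{\gamma'}$. Then the smooth function $U\rho$ has the same mean value on all closed geodesics. On a closed negatively curved manifold, a smooth function whose integrals over all closed geodesics vanish is zero \cite{gk}, \cite{cs}. Thus $U\rho$ is constant and $\rho=0$. The Hahn-Banach theorem gives the required density.
\end{proof}

By a theorem of Contreras \cite{contreras}, on any closed manifold of dimension at least two the smooth metrics whose geodesic flow has a nontrivial hyperbolic basic set form an open and dense set in the $C^2$ topology. Such a basic set is transitive and contains infinitely many closed orbits. The next statement therefore applies to these metrics.

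\begin{prop}\label{pr:generic}
Assume $g_s$ has a transitive hyperbolic set $\Lambda$ with infinitely many closed orbits. Then $(Q,U)$ is admissible for all $U$ in a dense $G_\delta$ subset of the smooth symmetric functions on $Q\times Q$.
\end{prop}

\begin{proof}
Geometrically distinct closed geodesics carry mutually singular measures. The span $\mathcal N$ of the differences $\rho_\gamma-\rho_{\gamma'}$ is therefore infinite-dimensional. Given $\psi\in C^\infty(Q)$ and $k\geq1$, consider the set of $U$ such that $\|U\rho-\psi\|_{C^k}<1/k$ for some $\rho\in\mathcal N$. This set is open.

To see that it is dense, start from a symmetric kernel of finite rank $U_0=\sum c_{ij}f_i\otimes f_j$; such kernels are dense. Choose a nonzero $\rho\in\mathcal N$ which annihilates $\psi$ and all $f_i$, and a smooth $\chi$ with $\langle\rho,\chi\rangle=1$. For any $\theta\neq0$ the kernel $U:=U_0+\theta(\psi\otimes\chi+\chi\otimes\psi)$ satisfies $U(\rho/\theta)=\psi$. We conclude by intersecting over all $k$ and a countable dense family of functions $\psi$.
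\end{proof}

\section{The dynamics of discrete measures}\label{s:discrete}

In Sections \ref{s:discrete} through \ref{s:chains} we fix an admissible pair, an energy $E$ and an integer $N\geq2$. Unless stated otherwise, the constants $c,C>0$ and those implicit in $O(\cdot)$ depend only on these data. They never depend on the mass $m$ introduced below.

Set $\calZ:=(TQ)^N\subset\R^{2DN}$, with its product symplectic form $\Omega$ and the corresponding volume. For $Z=(z_1,\dots,z_N)\in\calZ$ define
$$\mu_Z:=\frac1N\sum_{i}\delta_{z_i},\qquad \Delta(Z):=\min_i\prod_{j\neq i}|z_i-z_j|.$$
The function $\Delta$ will measure how well the atoms can be steered independently.

\subsection{Choice of closed geodesics}

\begin{lemma}\label{l:interpolation}
There exist distinct closed orbits $\gamma_1,\dots,\gamma_K\subset\Lambda$ with the following property. Set $\phi_a:=\phi_{\gamma_a}$ and $\bar\phi:=K^{-1}\sum_a\phi_a$. Then, for all $x_j\in Q$, all $\eta_j\in T_{x_j}Q$ and each $i$,
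$$\max_a\Bigl|\sum_{j=1}^N\langle\nabla(\phi_a-\bar\phi)(x_j),\eta_j\rangle\Bigr|\geq c\,|\eta_i|\prod_{j\neq i}|x_i-x_j|.$$
\end{lemma}

\begin{proof}
Set $\ell(\psi):=\sum_j\langle\nabla\psi(x_j),\eta_j\rangle$. Fix a basis $\{p_b\}$ of the polynomials on $\R^D$ of degree at most $2N-1$, and set $\|\ell\|:=\max_b|\ell(p_b)|$.

A finite number of sufficiently thin equatorial bands cannot cover the sphere. Hence there is a unit vector $e$ such that $|\langle e,\xi\rangle|\geq c|\xi|$ for $\xi=\eta_i$ and for all $\xi=x_i-x_j$. Define $f$ by $f(0)=0$ and $f'(t)=\prod_{j\neq i}(t-\langle e,x_j\rangle)$. The polynomial $p(x):=f(\langle e,x\rangle)$ has degree $N$ and bounded coefficients, and $\ell(p)=\langle e,\eta_i\rangle\prod_{j\neq i}\langle e,x_i-x_j\rangle$. Thus
\begin{equation}\label{eq:ell}
\|\ell\|\geq c\,|\eta_i|\prod_{j\neq i}|x_i-x_j|.
\end{equation}

Now extend functions from $Q$ to $\R^D$ by means of a fixed tubular neighbourhood and cutoff. By Section \ref{ss:kergin}, for each $\psi\in C^\infty(Q)$ there is a polynomial of degree at most $2N-1$ which has the same differential as $\psi$ at $x_1,\dots,x_N$ and whose coefficients are bounded by $C\|\psi\|_{C^{2N}}$. Hence
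$$|\ell(\psi)|\leq C'\|\ell\|\,\|\psi\|_{C^{2N}},$$
with $C'$ independent of the $x_j$ and $\eta_j$. By admissibility we can choose finite combinations $\psi_b$ of constants and differences $\phi_\gamma-\phi_{\gamma'}$ with $\|\psi_b-p_b\|_{C^{2N}(Q)}\leq1/(2C')$. Then $\max_b|\ell(\psi_b)|\geq\|\ell\|/2$. Let $\gamma_1,\dots,\gamma_K$ be the orbits which appear in the $\psi_b$. Each $\psi_b$ is a fixed combination of a constant and of the $\phi_a-\bar\phi$, so Equation \ref{eq:ell} gives the result.
\end{proof}

\subsection{Heavy atoms and one light atom}
Let $m\in(0,1/2]$. The flow $\Phi_t$ preserves the set of measures
\begin{equation}\label{eq:state}
(1-m)\,\mu_Z+m\,\delta_{(q,\dot q)}.
\end{equation}
To describe the motion of $Z$, set
$$H_m(Z):=\frac{1-m}{N}\Bigl(\frac12\sum_i|v_i|^2+\frac{1-m}{2N}\sum_{i,j}U(x_i,x_j)+m\sum_i\bar\phi(x_i)\Bigr).$$
For $m=0$ this formula gives $H_0(Z)=\calH(\mu_Z)$. Let $B_m$ be the Hamiltonian vector field of $\frac{N}{1-m}H_m$ and let $F^t$ be its flow. It preserves $H_m$, $\Omega$ and the volume. Equation \ref{eq:vlasov} for the heavy atoms becomes
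\begin{equation}\label{eq:heavy}
\dot Z=B_m(Z)+mP(Z,q),\qquad P(Z,q):=\bigl(0,\nabla\bar\phi(x_i)-\nabla_xU(x_i,q)\bigr)_{i=1}^N.
\end{equation}
The force on the light atom is a smooth function of $q$ and of the $x_i$, with bounds independent of $m$. We define the \textit{depth} of $Z$ to be
$$h(Z):=\frac{E-H_m(Z)}{m}.$$
Notice that $h\leq C/m$. The measure in Equation \ref{eq:state} has energy $E$ iff
\begin{equation}\label{eq:energy}
\frac12|\dot q|^2=h(Z)-\frac{1-m}{N}\sum_i\bigl(U(x_i,q)-\bar\phi(x_i)\bigr)-\frac m2U(q,q).
\end{equation}
In particular $|\dot q|^2=2h(Z)+O(1)$.

All configurations $Z$ considered below lie in a fixed compact subset of $\calZ$. We extend $B_m$, $P$ and the force on the light atom from a neighbourhood of this set to smooth compactly supported functions of $Z\in\R^{2DN}$, with bounds independent of $m$.

Along an orbit of $F^t$ all atoms solve the same time-dependent ODE. Therefore
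\begin{equation}\label{eq:separation}
c\,|z_i(0)-z_j(0)|\leq|z_i(t)-z_j(t)|\leq C\,|z_i(0)-z_j(0)|\qquad\mbox{for }|t|\leq2.
\end{equation}

\subsection{The linearized control problem}
Assume $H_m(Z)\leq E$ and $\tau\in[1,2]$. For $t\in[0,\tau]$ and $q\in Q$ set
\begin{equation}\label{eq:G}
G(t,q):=DF^{\tau-t}(F^tZ)\,P(F^tZ,q),\qquad G_a(t):=\int_QG(t,q)\,d\rho_{\gamma_a}(q).
\end{equation}
These functions take values in $T_{F^\tau Z}\calZ$ and are uniformly bounded in $C^2$. By the choice of $\bar\phi$ we have $\sum_aG_a=0$. A \textit{schedule} is a piecewise constant function $a(t)$ with values in $\{1,\dots,K\}$.

\begin{lemma}\label{l:control}
There exists $c_0\in(0,1)$, independent of $m$, $Z$ and $\tau$, with the following property. For each $b\in T_{F^\tau Z}\calZ$ with $|b|\leq3c_0\Delta(Z)$ and each integer $l\geq1$, there is a schedule on $[0,\tau]$ with at most $Cl$ pieces such that
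$$\Bigl|\int_0^\tau G_{a(t)}(t)\,dt-b\Bigr|\leq Cl^{-2}.$$
\end{lemma}

\begin{proof}
We first look for measurable weights $\theta_a(t)\geq0$ with $\sum_a\theta_a=1$ and
\begin{equation}\label{eq:relaxed}
b=\int_0^\tau\sum_a\theta_aG_a\,dt.
\end{equation}
The vectors of this form make up a compact convex set containing $0$. Since $\sum G_a=0$, its support function at a unit vector $\xi$ is
$$\int_0^\tau\max_a\langle\xi,G_a\rangle\,dt\geq\frac1K\int_0^\tau\max_a|\langle\xi,G_a\rangle|\,dt.$$
It suffices to bound this below by $c\Delta(Z)$, and we may assume $\Delta(Z)>0$.

Let $J(t)=(\eta(t),\dot\eta(t))$ be the solution of the linearized equation along $F^tZ$ such that $\langle\xi,\cdot\rangle=\Omega(\cdot,J(\tau))$ on $T_{F^\tau Z}\calZ$. Since $F^t$ preserves $\Omega$,
\begin{equation}\label{eq:dual}
|\langle\xi,G_a(t)\rangle|=\Bigl|\sum_j\langle\nabla(\phi_a-\bar\phi)(x_j(t)),\eta_j(t)\rangle\Bigr|.
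\end{equation}
Let $f$ be either $\eta$ or one of the functions $(x_i(t)-x_j(t))/|z_i(0)-z_j(0)|$. By Gronwall's lemma and Equation \ref{eq:separation}, $c\leq|f|+|\dot f|\leq C$ and $|\ddot f|\leq C$. Taylor's formula then shows that the maximum of $|f|$ on any interval is bounded below in terms of the length of that interval. As $f$ is Lipschitz, half of this bound persists on a subinterval of controlled length. Apply this to each $f$ in turn. We obtain an interval of length at least $c$ on which
$$|\eta(t)|\geq c,\qquad|x_i(t)-x_j(t)|\geq c\,|z_i(0)-z_j(0)|\quad\mbox{for all }i\neq j.$$
On this interval Equation \ref{eq:dual} and Lemma \ref{l:interpolation} give $\max_a|\langle\xi,G_a\rangle|\geq c\Delta(Z)$. Thus Equation \ref{eq:relaxed} can be solved if $c_0$ is small.

We now replace the weights by a schedule. Divide $[0,\tau]$ into $l$ equal intervals $I$. It is enough to find on each $I$ a schedule with boundedly many pieces such that the indicator functions of the sets $\{a(t)=a\}$ have the same moments $\int_I\theta_a\,dt$ and $\int_It\,\theta_a\,dt$ as the weights. Indeed, Taylor's formula then bounds the error on $I$ by $Cl^{-3}$.

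A linear function of these $2K$ moments has the form $\int_I\sum\theta_a\alpha_a\,dt$, with each $\alpha_a$ affine. It is maximized by selecting the largest $\alpha_a$ at each time, which can be done by a schedule with at most $K$ pieces. The moments of such schedules form a compact set, so the moments of $\theta$ lie in its convex hull. By Carath\'eodory's theorem we may thus assume that $\theta$ is a convex combination of $2K+1$ such schedules. In particular $\theta$ is piecewise constant, with boundedly many pieces. On each piece we run through the indices $1,\dots,K,K,\dots,1$, spending the fraction $\theta_a/2$ of the time on each occurrence of $a$. By symmetry this reproduces both moments.
\end{proof}

\subsection{A volume estimate}

\begin{lemma}\label{l:volume}
For all $A,h_0\geq1$,
$$\vol\{Z:\ h(Z)>h_0,\ \Delta(Z)\leq A\,h(Z)^{-1/3}\}\leq CA^{7/2}h_0^{-1/6}\,m.$$
\end{lemma}

\begin{proof}
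We claim that, for any bounded interval $I\subset(-\infty,E]$,
\begin{equation}\label{eq:moment}
\int_{\{H_m\in I\}}\Delta^{-7/2}\,d\vol\leq C|I|.
\end{equation}
It suffices to integrate $\prod_{j\neq i}|z_i-z_j|^{-7/2}$ for a fixed $i$. Given the positions, identify each $T_{x_j}Q$ with $T_{x_i}Q$ by parallel transport along a shortest geodesic, and write $v_j=v_i+w_j$. The velocities are bounded, so $|z_i-z_j|\geq c(|x_i-x_j|+|w_j|)$.

For fixed positions and fixed $w_j$, the function $H_m$ equals $\frac{1-m}2|v_i+\bar w|^2$ plus a constant, where $\bar w:=N^{-1}\sum w_j$. The condition $H_m\in I$ thus confines $v_i$ to a bounded annulus whose squared radii differ by at most $4|I|$. Since $d\geq2$, its measure is at most $C|I|$. The remaining integral is finite, because $(|x_i-x_j|+|w_j|)^{-7/2}$ is locally integrable in the $2d\geq4$ variables $(x_j,w_j)$. This proves Equation \ref{eq:moment}.

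By Chebyshev's inequality, the part of our set on which $2^kh_0<h\leq2^{k+1}h_0$ has volume at most $Cm\,2^kh_0\cdot A^{7/2}(2^kh_0)^{-7/6}$. We conclude by summing over $k\geq0$.
\end{proof}

\section{Steering by a light atom}\label{s:steering}

The aim of this section is to turn Lemma \ref{l:control} into a statement about true solutions. Throughout we fix $\tau\in[1,2]$ and points $Z_0,\dots,Z_n\in\calZ$ of positive depth such that
\begin{equation}\label{eq:jumps}
|Z_{k+1}-F^\tau Z_k|\leq2c_0\,m\,\Delta(Z_k)\qquad\mbox{for }0\leq k<n.
\end{equation}
No constant will depend on $\tau$, on $n$ or on these points.

\subsection{Slow and fast variables}
Fix a smooth function $\chi$ which equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. Define a smooth curve in $\R^{2DN}$ by
$$Z^*(k\tau+t):=(1-\chi(t))\,F^tZ_k+\chi(t)\,F^{t-\tau}Z_{k+1},\qquad0\leq t\leq\tau,$$
and continue it by the flow $F^t$ outside $[0,n\tau]$. Then $Z^*(k\tau)=Z_k$. By Equation \ref{eq:jumps} the two orbits in this formula are $O(m)$ apart in $C^2$. Hence $e(t):=(\dot Z^*-B_m(Z^*))/m$ is bounded in $C^1$.

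Given a solution of the form in Equation \ref{eq:state}, write $Z(t)=Z^*(t)+m\zeta(t)$. Equation \ref{eq:heavy} becomes
\begin{equation}\label{eq:zeta}
\dot\zeta=\Bigl(\int_0^1DB_m(Z^*+\theta m\zeta)\,d\theta\Bigr)\zeta+P(Z^*+m\zeta,q)-e(t).
\end{equation}
In particular $|\dot\zeta|\leq C(1+|\zeta|)$, so there is a constant $M$ such that
\begin{equation}\label{eq:apriori}
|\zeta(k\tau)|\leq1\quad\Longrightarrow\quad|\zeta(t)|\leq M-1\ \mbox{ for }|t-k\tau|\leq3.
\end{equation}
For $|\zeta|\leq M$ the right hand side of Equation \ref{eq:zeta} is bounded in $C^1$ as a function of $(t,\zeta,q)$.

For the light atom set $\eps:=1/|\dot q|$ and $y:=(q,\eps\dot q)\in SQ$. Its speed has bounded time derivative. Thus, if $\eps$ is small, it varies by less than a factor $2$ during any time interval of length $6$. We now use the arclength $s$ of the light atom as the independent variable, and we collect the slow variables into $w:=(t,\log\eps,\zeta)$. The equations take the form
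\begin{equation}\label{eq:slowfast}
\frac{dy}{ds}=X(y)+\eps^2Y(y,w),\qquad\frac{dw}{ds}=\eps R(y,w),
\end{equation}
where $X$ generates the geodesic flow. The functions $Y$ and $R$ are uniformly bounded in $C^1$ on the region $|\zeta|\leq M$, $\eps\leq1$.

We use the sections $S_p$, the coordinates $u=(u^+,u^-)$, the radius $r$ and the links of Section \ref{ss:hyperbolic}. The vector field in Equation \ref{eq:slowfast} differs from $(X,0)$ by $(O(\eps^2),O(\eps))$ in $C^1$. For small $\eps$ and $|\zeta|\leq M-1$, each link $(p,p')$ therefore determines a transition map from $\{y\in S_p,\ |u|\leq r\}$ to $\{y\in S_{p'}\}$. By Lemma \ref{l:sections} it has the form
\begin{equation}\label{eq:transition}
\bar u=(T^+u^+,T^-u^-)+f(u)+O(\eps^2),\qquad\bar w=w+O(\eps).
\end{equation}
The error terms satisfy the same bounds after one differentiation in $(u,w)$. A transition takes a time between $c\eps$ and $C\eps$.

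\subsection{Discs}
Let $L$ be a constant, to be fixed in the next lemma.

\begin{definition}
A \textit{disc over} $p\in\Lambda$ is a graph
$$\disc=\{(u^+,u^-(u^+),w(u^+)):|u^+|\leq r\},$$
in the coordinates of $S_p$, such that $|u^-|\leq r$, $\Lip u^-\leq1$ and $\Lip w\leq L\eps_\disc$. Here $\eps_\disc$ is the value of $\eps$ at $u^+=0$.
\end{definition}

\begin{lemma}\label{l:disc}
One can choose $L$ and $\eps_*>0$ so that the following holds. Let $\disc$ be a disc over $p$ on which $|\zeta|\leq M-1$ and $\eps\leq\eps_*$, and let $(p,p')$ be a link. Then the image of $\disc$ under the transition map contains a disc over $p'$.
\end{lemma}

\begin{proof}
We will choose $\eps_*$ after $L$, so small that $L\eps_*\leq1$ and that $\eps$ varies by less than a factor $2$ on $\disc$ and its image. On $\disc$, Equation \ref{eq:transition} then reads
$$\bar u^\pm=T^\pm u^\pm+\kappa^\pm(u^+),\qquad|\kappa^\pm|\leq r/4,\qquad\Lip\kappa^\pm\leq1/8.$$
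For $|\bar u^+|\leq r$ the map $u^+\mapsto(T^+)^{-1}(\bar u^+-\kappa^+(u^+))$ is a contraction of the ball of radius $r$. Its fixed point is a $\frac17$-Lipschitz function of $\bar u^+$. The image of $\disc$ thus contains a graph over $\{|\bar u^+|\leq r\}$, on which $|\bar u^-|\leq r$ and $\Lip\bar u^-\leq1$. Furthermore $\Lip\bar w\leq(L+C_0)\eps_\disc/7$, where $C_0$ comes from Equation \ref{eq:transition} and is independent of $L$. If $L:=C_0$ this is less than $L\eps_\disc/2$, so the graph is a disc.
\end{proof}

\subsection{Averaging along a closed geodesic}

\begin{lemma}\label{l:averaging}
Let $p_0\in\gamma_a$ and $p_{j+1}:=g_{s_0}p_j$. Suppose that, during a time interval $I$ of length at most $3$, a solution performs the transitions $(p_j,p_{j+1})$, $0\leq j<J$. Suppose that $|u|\leq r$ on each of these sections, and that $|\zeta|\leq M-1$ and $\bar\eps:=\max_I\eps\leq\eps_*$. Then, for any $G\in C^2(I\times Q)$,
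$$\Bigl|\int_I\Bigl(G(t,q(t))-\int_QG(t,\cdot)\,d\rho_{\gamma_a}\Bigr)dt\Bigr|\leq C\bar\eps\,\|G\|_{C^2}.$$
\end{lemma}

\begin{proof}
Let $u_j$ be the coordinates of the solution on $S_{p_j}$. For these links $f(0)=0$, so Equation \ref{eq:transition} gives
$$|u^-_{j+1}|\leq\tfrac18|u_j^-|+\tfrac1{16}|u_j|+C\bar\eps^2,\qquad|u^+_j|\leq\tfrac18|u^+_{j+1}|+\tfrac1{16}|u_j|+C\bar\eps^2.$$
Sum these inequalities over $j$. Since $|u^-_0|,|u^+_J|\leq r$ and $J\leq C/\bar\eps$, we find $\sum|u_j|\leq C$. During the $j$-th transition $\dist(y,\gamma_a)\leq C(|u_j|+\bar\eps^2)$. Therefore
\begin{equation}\label{eq:close}
\int_I\dist(y(t),\gamma_a)\,dt\leq C\bar\eps.
\end{equation}

We may assume that $\|G\|_{C^2}\leq1$ and that each $G(t,\cdot)$ has mean zero on $\gamma_a$. Solve $X\Psi(t,\cdot)=G(t,\cdot)$ along the circle $\gamma_a\subset SQ$, with $\Psi(t,\cdot)$ of mean zero. Extend $\Psi$ to $I\times SQ$ with bounded $C^2$ norm. Then $G-X\Psi=O(\dist(y,\gamma_a))$, while Equation \ref{eq:slowfast} gives
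$$\frac d{dt}\bigl(\eps\,\Psi(t,y)\bigr)=X\Psi+O(\eps).$$
We integrate over $I$ and use Equation \ref{eq:close}.
\end{proof}

\subsection{Following a pseudo-orbit}

\begin{prop}\label{pr:steering}
There exist constants $A,h_*\geq1$ with the following property. Suppose that, in addition to Equation \ref{eq:jumps},
$$h(Z_k)\geq h_*\ \mbox{ for }k\leq n,\qquad\Delta(Z_k)\geq A\,h(Z_k)^{-1/3}\ \mbox{ for }k<n.$$
Then there is a solution of energy $E$, of the form in Equation \ref{eq:state}, such that $Z(0)=Z_0$ and $|Z(k\tau)-Z_k|\leq m$ for all $k\leq n$.
\end{prop}

\begin{proof}
Set $\eps_k:=h(Z_k)^{-1/2}$. We will choose a constant $C_1$, then $A$, then $h_*$, the last so large that in particular $C_1\eps_k^{2/3}\leq1$. The constants $c$, $C$ below are independent of these three choices.

Equation \ref{eq:jumps} gives $h(Z_{k+1})=h(Z_k)+O(1)$, so $\eps_k$ and $\eps_{k+1}$ differ by less than a factor $2$. Consider a solution of energy $E$ with $|\zeta(k\tau)|\leq1$. By Equation \ref{eq:apriori} it stays within $O(m)$ of $F^{t-k\tau}Z_k$ for $|t-k\tau|\leq3$. Equation \ref{eq:energy} then shows that $c\eps_k\leq\eps\leq C\eps_k$ at these times. Thus Lemmas \ref{l:disc} and \ref{l:averaging} apply there if $h_*$ is large.

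We start from the following disc over an arbitrary point of $\Lambda$. Set $u^-=0$, $t=0$, $\zeta=0$, and define $\eps$ by Equation \ref{eq:energy}. This is a disc because $\Lip(\log\eps)=O(\eps_0^2)$. All later discs will be obtained from it by Lemma \ref{l:disc}. Their points thus lie on solutions of energy $E$ with $Z(0)=Z_0$, and these solutions pass through all the earlier discs. Let $t(\disc)$ denote the least value of $t$ on a disc $\disc$. Each application of Lemma \ref{l:disc} increases it by an amount between $c\eps_\disc$ and $C\eps_\disc$.

We construct by induction discs $\disc_k$ such that $k\tau\leq t(\disc_k)\leq k\tau+C\eps_k$ and such that every solution through $\disc_k$ satisfies
\begin{equation}\label{eq:induction}
|\zeta(k\tau)|\leq C_1\eps_k^{2/3}.
\end{equation}
The initial disc serves as $\disc_0$. Assume that $\disc_k$ has been constructed and that $k<n$.

\textit{Choice of a schedule.} Pick one solution through $\disc_k$ and let $\hat Z$ be its value of $Z(k\tau)$. On $\disc_k$ we have $t=k\tau+O(\eps_k)$, and $\zeta$ varies by $O(\eps_k)$. Since $\dot\zeta$ is bounded, every solution through $\disc_k$ satisfies
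\begin{equation}\label{eq:spread}
|Z(k\tau)-\hat Z|\leq Cm\eps_k.
\end{equation}
Let $b$ be the orthogonal projection of $(Z_{k+1}-F^\tau\hat Z)/m$ to $T_{F^\tau Z_k}\calZ$. The points $Z_{k+1}$ and $F^\tau\hat Z$ lie on $\calZ$ within $O(m)$ of $F^\tau Z_k$, so
\begin{equation}\label{eq:b}
Z_{k+1}=F^\tau\hat Z+mb+O(m^2).
\end{equation}
Equations \ref{eq:jumps} and \ref{eq:induction} give $|b|\leq2c_0\Delta(Z_k)+CC_1\eps_k^{2/3}$. We choose $A\geq CC_1/c_0$, so that $|b|\leq3c_0\Delta(Z_k)$. Define $G$ by Equation \ref{eq:G} with $Z=Z_k$. Let $a(t)$ be the schedule which Lemma \ref{l:control} provides for $b$ and for $l:=\lceil\eps_k^{-1/3}\rceil$.

\textit{Execution of the schedule.} Suppose the current disc $\disc$ lies over $p$ and $t(\disc)<(k+1)\tau$. Set $a:=a(t(\disc)-k\tau)$. If $p\in\gamma_a$, use the link $(p,g_{s_0}p)$. Otherwise use the first link of a shortest sequence of links from $p$ to $\gamma_a$. Lemma \ref{l:disc} gives the next disc. Let $\disc_{k+1}$ be the first disc so obtained with $t(\disc_{k+1})\geq(k+1)\tau$.

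\textit{Estimate of the error.} Consider any solution through $\disc_{k+1}$ and any piece of the schedule, with value $a$. By Lemma \ref{l:sections}(ii) the base points reach $\gamma_a$ after boundedly many transitions, unless the piece ends first. They then stay on $\gamma_a$ until the piece ends. Thus, apart from a set of times of measure $O(\eps_k)$, the piece is an interval to which Lemma \ref{l:averaging} applies. There are at most $Cl$ pieces, so
\begin{equation}\label{eq:executed}
\int_0^\tau G(t,q(k\tau+t))\,dt=b+O(l\eps_k+l^{-2})=b+O(\eps_k^{2/3}).
\end{equation}
On the other hand, by Equation \ref{eq:heavy},
$$\frac d{dt}F^{\tau-t}\bigl(Z(k\tau+t)\bigr)=m\,DF^{\tau-t}(Z)P(Z,q)=m\,G(t,q(k\tau+t))+O(m^2).$$
We integrate this over $[0,\tau]$ and use Equations \ref{eq:spread}, \ref{eq:b} and \ref{eq:executed}. Since $m\leq C\eps_k^2$, the result is
$$|Z((k+1)\tau)-Z_{k+1}|\leq Cm\bigl(\eps_k+\eps_k^{2/3}+m\bigr)\leq Cm\,\eps_{k+1}^{2/3}.$$
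We define $C_1$ to be this last constant. Then Equation \ref{eq:induction} holds for $k+1$, and the induction is complete. Any solution through $\disc_n$ has the required properties.
\end{proof}

\section{Existence of pseudo-orbits}\label{s:chains}

We now construct sequences to which Proposition \ref{pr:steering} applies. Let $A$, $h_*$ be as in that proposition. Given $h_0\geq h_*$, consider the bounded open sets
$$\calD:=\{Z\in\calZ:h(Z)>h_0\},\qquad\calG:=\{Z\in\calD:\Delta(Z)>A\,h(Z)^{-1/3}\}.$$
The set $\calD$ is invariant under $F^t$.

\begin{definition}
A \textit{chain of length $n$} is a sequence $Z_0,\dots,Z_n\in\calD$ such that, for all $k<n$,
$$Z_k\in\calG,\qquad|Z_{k+1}-F^1Z_k|<c_0\,m\,\Delta(Z_k).$$
\end{definition}

\begin{prop}\label{pr:chains}
Let $Z$, $Z'$ be regular points of $H_0$ on the level $E$, with $\Delta(Z),\Delta(Z')>0$. Assume they are joined by a path which, except for its endpoints, lies in $\{H_0<E\}$. Let $\calV$, $\calV'$ be neighbourhoods of $Z$, $Z'$. Then there exists $h_0\geq h_*$ such that, for every sufficiently small $m$, there are arbitrarily long chains which begin in $\calV\cap\{h<2h_0\}$ and end in $\calV'\cap\{h<2h_0\}$.
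\end{prop}

\begin{proof}
We first cover a path from $Z$ to $Z'$ by coordinate boxes. Choose functions $\beta=(\beta_1,\dots,\beta_{2dN-1})$, vanishing at $Z$, which complete $H_0$ to a coordinate system near $Z$. For small $m$ the functions $(\beta,H_m)$ are also coordinates, with uniform bounds. The \textit{first box} is
$$\{|\beta_i|<\delta\mbox{ for all }i,\quad E-\delta<H_m<E-mh_0\}.$$
Here $\delta$ is fixed so small that the box lies in $\calV$ and stays away from $\{\Delta=0\}$. We call the lines $\beta=\mathrm{const}$ \textit{vertical}. The \textit{last box} is defined in the same way near $Z'$.

The set $\{\Delta=0\}$ is a finite union of closed submanifolds of codimension $2d$, so removing it does not disconnect any component of $\{H_0<E\}$. We can therefore join the first box to the last by finitely many coordinate boxes, independent of $m$, whose closures lie in $\{H_0<E,\ \Delta>0\}$. If $m$ is small in terms of $h_0$, all boxes lie in $\calD$ and consecutive boxes overlap in a set of volume at least $c$. In the rest of the proof the constants may depend on the boxes, but not on $h_0$ or $m$.

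Let $\calR_n$ be the set of endpoints of the chains of length at least $n$ which begin in the part $\{h<2h_0\}$ of the first box. Set $\calS_n:=F^1(\calR_n\cap\calG)$. These sets are open, and
$$\calS_n\subset\calR_{n+1}\subset\calR_n\subset\calD.$$
Write $\sigma:=h_0^{-1/6}$. Since $F^1$ preserves volume, Lemma \ref{l:volume} gives
\begin{equation}\label{eq:loss}
\vol(\calR_n\setminus\calS_n)=\vol(\calR_n\setminus\calG)\leq C\sigma m.
\end{equation}
By Equation \ref{eq:separation}, $\Delta\geq c$ on the preimages of the boxes under $F^1$. It follows that, within each box, all points at coordinate distance less than $cm$ from $\calS_n$ belong to $\calR_n$.

Call a coordinate line of a box \textit{exceptional} if it meets $\calS_n$ but is not contained in $\calR_n$. On such a line, move from a point outside $\calR_n$ towards the nearest part of $\calS_n$ on that line. The last segment of length $cm$ lies in $\calR_n\setminus\calS_n$. By Equation \ref{eq:loss} and Fubini's theorem, in each coordinate direction the exceptional lines form a fraction at most $C\sigma$ of all lines.

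Let $\theta_n$ be the fraction of a given box occupied by $\calR_n$, measured in coordinates. Choose two independent uniformly distributed points of the box, and pass from the first to the second by changing one coordinate at a time. Each intermediate point is uniformly distributed. If the first point is in $\calR_n$ and the second is not, then one of the steps leaves $\calR_n$. That step either starts in $\calR_n\setminus\calS_n$ or runs along an exceptional line. Hence
$$\theta_n(1-\theta_n)\leq C\sigma.$$
Thus either $\theta_n\leq2C\sigma$ or $\theta_n\geq1-2C\sigma$. In the second case we say that $\calR_n$ \textit{fills} the box.

We claim that, if $h_0$ is large, every $\calR_n$ fills every box. Each vertical line of the first box contains a segment of length $mh_0\geq m$ on which $h<2h_0$, and this segment lies in $\calR_0$. By Equation \ref{eq:loss}, the vertical lines which miss $\calS_0$ form a fraction at most $C\sigma$. The remaining ones are exceptional or contained in $\calR_0$. Therefore $\calR_0$ fills the first box. If $\calR_0$ fills one box, it occupies a fraction at least $c-C\sigma$ of the next, and so fills that one too. Finally, $\calS_n\subset\calR_{n+1}$ and Equation \ref{eq:loss} give $\theta_{n+1}\geq\theta_n-C\sigma m$. Thus $\theta_n$ cannot pass from the second alternative to the first as $n$ increases. This proves the claim.

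In particular $\calS_n$ meets all but a fraction $C\sigma$ of the vertical lines of the last box. One of these lines is not exceptional, so it is contained in $\calR_n$. It contains points with $h<2h_0$. Since $n$ is arbitrary, the proposition follows.
\end{proof}

\section{Mixing on energy shells}\label{s:mixing}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Let $(Q,U)$ be an admissible pair, for example one of those in Propositions \ref{pr:negative} and \ref{pr:generic}. Then the Vlasov flow is topologically mixing on every energy shell $\Sigma$. That is, for any two open sets $\calO,\calO'\subset\Me$ which meet $\Sigma$, there exists $T_0$ such that
$$\Phi_T(\calO\cap\Sigma)\cap\calO'\neq\emptyset\qquad\mbox{for all }T\geq T_0.$$
\end{theorem}

\begin{proof}
Choose $\mu\in\calO\cap\Sigma^\circ$ and $\mu'\in\calO'\cap\Sigma^\circ$. After shrinking $\calO$ we may assume that the projections of all its elements lie in $\calC$. By Lemma \ref{l:shell}(ii), for large $N$ there are $Z,Z'\in(TQ)^N$ with $\Delta(Z),\Delta(Z')>0$ such that $\mu_Z\in\calO\cap\Sigma^\circ$ and $\mu_{Z'}\in\calO'\cap\Sigma^\circ$, and these measures tend to $\mu$, $\mu'$ as $N\rightarrow\infty$. Their kinetic energy is positive, so $Z$ and $Z'$ are regular points of $H_0$.

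We check that, for large $N$ and after relabelling $Z'$, they are joined by a path as in Proposition \ref{pr:chains}. Join $\rho_\mu$ to $\rho_{\mu'}$ by a path in $\calC$. For some $\delta>0$ we have $\calU<E$ on the $5\delta$-neighbourhood of this path, in the Wasserstein distance of $Q$. Choose finitely many successive points of the path, including its endpoints, at consecutive distances less than $\delta$. For large $N$ each is within $\delta$ of a measure with $N$ equal atoms; at the endpoints we use the projections of $\mu_Z$ and $\mu_{Z'}$. Two such measures have an optimal coupling given by a permutation. Moving the matched atoms along shortest geodesics, we obtain a path in $Q^N$ on which the potential energy is less than $E$. To go from $Z$ to $Z'$, shrink the velocities to zero, follow this path, and then expand the velocities of $Z'$.

Now fix $N$. Choose compact neighbourhoods $\calV$, $\calV'$ of $Z$, $Z'$ which the map $Z\mapsto\mu_Z$ sends into $\calO$, $\calO'$. Let $h_0$ be given by Proposition \ref{pr:chains}. Consider a measure of energy $E$ as in Equation \ref{eq:state}, whose heavy configuration is within distance $m$ of $\calV\cap\{h<2h_0\}$. By Equation \ref{eq:energy} its light atom satisfies $|\dot q|^2\leq4h_0+C$. This bound is independent of $m$, so for small $m$ every such measure lies in $\calO$, and hence in $\Sigma$. The corresponding measures for $\calV'$ lie in $\calO'$. We fix $m$ small enough for this, for Proposition \ref{pr:chains} and for Equation \ref{eq:final} below.

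Since $\calD$ is bounded, a sufficiently long chain $Z_0,\dots,Z_n$ from Proposition \ref{pr:chains} contains two points with $|Z_i-Z_j|<m^2$ and $i<j$. By repeating the block $Z_i,\dots,Z_{j-1}$ we obtain sequences with the same endpoints and with lengths $n+l(j-i)$, for all $l\geq0$. Every sufficiently large $T$ can be written as
$$T=\tau\,(n+l(j-i)),\qquad1\leq\tau\leq1+m^2.$$
On $\calG$ we have $\Delta\geq cm^{1/3}$, because $h\leq C/m$. Consecutive points of the new sequence therefore satisfy
\begin{equation}\label{eq:final}
|Z_{k+1}-F^\tau Z_k|\leq c_0m\Delta(Z_k)+Cm^2\leq2c_0m\Delta(Z_k).
\end{equation}
Proposition \ref{pr:steering} now gives a solution of energy $E$ which starts in $\calO\cap\Sigma$ and lies in $\calO'$ at time $T$.
\end{proof}

\subsection{Consequences}
We continue to assume that $(Q,U)$ is admissible, and we let $E$, $\calC$, $\Sigma$ be as in Definition \ref{def:shell}.

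\begin{corollary}[The quasi-ergodic hypothesis]
For all $\mu$ in a dense $G_\delta$ subset of $\Sigma$, the forward orbit $\{\Phi_t\mu:t\geq0\}$ is dense in $\Sigma$.
\end{corollary}

\begin{proof}
For each member of a countable basis of nonempty open subsets of $\Sigma$, the points whose forward orbit enters it form an open set. By Theorem \ref{th:main} this set is dense. Since $\Sigma$ is Polish, Baire's theorem applies.
\end{proof}

The light atom was only a device of the proof. The orbits can be taken to be classical solutions, or motions of identical particles.

\begin{corollary}\label{co:itinerary}
Let $\mu^1,\dots,\mu^k\in\M$ have energy $E$ and projections in $\calC$, and let $\delta>0$. Then there are times $0=t_1<\dots<t_k$ and a smooth solution of energy $E$ such that
$$W_2(\mu_{t_j},\mu^j)<\delta\qquad\mbox{for }j=1,\dots,k.$$
For every sufficiently large $N$ the same holds, with the same times, for a solution of energy $E$ consisting of $N$ atoms of mass $1/N$. Each $t_j$ with $j\geq2$ can be any number which is sufficiently large in terms of the data and of the preceding times.
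\end{corollary}

\begin{proof}
By Lemma \ref{l:shell}(iii) the sets $\calO_j:=\{\mu\in\Sigma:W_2(\mu,\mu^j)<\delta\}$ are nonempty, and they are open in $\Sigma$. Applying Theorem \ref{th:main} repeatedly, we find times such that the open set $\bigcap_j\Phi_{-t_j}\calO_j$ is nonempty. By Lemma \ref{l:shell}(ii) it contains initial data of both kinds.
\end{proof}

\begin{corollary}
(i) Let $I:\M\rightarrow\R$ be continuous and constant along all smooth solutions. Then $I$ is constant on $\{\mu\in\M:\calH(\mu)=E,\ \rho_\mu\in\calC\}$. In particular, if $\calU$ is convex then $I$ is a function of $\calH$ on the set of states with positive kinetic energy.

(ii) No stationary solution $\mu\in\M$ with positive kinetic energy is Lyapunov stable for $W_2$, even among smooth solutions of the same energy.
\end{corollary}

\begin{proof}
For (i), apply Corollary \ref{co:itinerary} with $k=2$ and let $\delta\rightarrow0$. For (ii), set $E:=\calH(\mu)$ and let $\calC$ be the component containing $\rho_\mu$. The set $\Sigma^\circ$ contains both discrete and absolutely continuous measures, so it contains some $\mu'\neq\mu$. By Corollary \ref{co:itinerary}, there are smooth solutions which start arbitrarily close to $\mu$ and come arbitrarily close to $\mu'$.
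\end{proof}

\subsection{Discussion}\label{ss:discussion}
A smooth solution is transported by Hamiltonian diffeomorphisms of $TQ$. It therefore stays in one leaf of the symplectic foliation considered in \cite{gkp}, and its density $f$ has infinitely many conserved quantities $\int\beta(f)\,dx\,dv$. Theorem \ref{th:main} shows that these conservation laws do not separate any two open subsets of a shell. This is consistent with the energy-Casimir method, since the quantities $\int\beta(f)$ are not continuous on $\M$. Our smooth solutions are obtained by mollifying atoms, and we have no bound on their densities. Stability theorems proved by that method thus make essential use of information about the density which the Wasserstein metric does not record.

The flow is well posed by Proposition \ref{pr:flow}, so mixing is a true long-time phenomenon. Nor does it rely on energy hidden at high velocities in the initial state. The speed of the light atom at the initial and final times is fixed before its mass is sent to zero, so its contribution to every moment is as small as we like.

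Our results are topological. We do not construct an ergodic invariant measure of full support, and we do not estimate $T_0$. Coulomb interactions without regularization are excluded, since atoms then have infinite energy. The flat torus is also excluded, although by Proposition \ref{pr:generic} the theorem applies to metrics arbitrarily $C^2$-close to it. In the flat case a translation-invariant potential conserves momentum. It is natural to ask whether the flow is then mixing on the joint level sets of energy and momentum. Our method does not answer this question, because a fast atom on a flat torus has no fast hyperbolic motion.

\appendix
\section{Review of hyperbolic sets and of interpolation}\label{s:review}

The material in this appendix is standard. We record it in the form used above.

\subsection{Hyperbolic sets}\label{ss:hyperbolic}
We refer to \cite{kh} for background. Let $X$ be the generator of $g_s$. A compact invariant set $\Lambda\subset SQ$ is \textit{hyperbolic} if it carries a continuous invariant splitting $T_pSQ=E_p^+\oplus E_p^-\oplus\R X(p)$ such that $Dg_{-s}|_{E^+}$ and $Dg_s|_{E^-}$ decay exponentially as $s\rightarrow+\infty$, uniformly in $p$. We call it \textit{transitive} if it is the $\omega$-limit set of one of its points.

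For $p\in\Lambda$, let $S_p$ be the image of a small ball of fixed radius in $E_p^+\oplus E_p^-$ under the exponential map of $SQ$. It is a hypersurface transverse to $X$, with coordinates $u=(u^+,u^-)$. We set $|u|:=\max(|u^+|,|u^-|)$. Given constants $s_0,\delta_0>0$, a \textit{link} is a pair $(p,p')$ of points of $\Lambda$ such that $\dist(g_{s_0}p,p')<\delta_0$.

\begin{lemma}\label{l:sections}
Let $\Lambda$ be a transitive hyperbolic set. One can choose $s_0,r,\delta_0>0$ so that the following statements hold.

(i) For each link $(p,p')$, the orbits starting in $\{|u|\leq r\}\subset S_p$ cross $S_{p'}$ after a length close to $s_0$, uniformly transversally. The resulting map is
$$u\mapsto(T^+u^+,T^-u^-)+f(u),$$
where $T^\pm:E^\pm_p\rightarrow E^\pm_{p'}$ are linear isomorphisms and
$$\|(T^+)^{-1}\|\leq\tfrac18,\qquad\|T^-\|\leq\tfrac18,\qquad\Lip f\leq\tfrac1{16},\qquad|f(0)|\leq\tfrac r{16}.$$
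If $p'=g_{s_0}p$ then $f(0)=0$.

(ii) For each closed orbit $\gamma\subset\Lambda$ there is a number $j_*$ such that every $p\in\Lambda$ can be joined to a point of $\gamma$ by at most $j_*$ consecutive links.
\end{lemma}

\begin{proof}
Choose $s_0$ so that $Dg_{-s_0}|_{E^+}$ and $Dg_{s_0}|_{E^-}$ have norm at most $1/10$. For small $r$ and $\delta_0$, the implicit function theorem defines the maps in (i) and bounds them uniformly in $C^2$. If $p'=g_{s_0}p$, the map fixes the origin and its derivative there is the restriction of $Dg_{s_0}$, which is block diagonal. For a general link let $T^\pm$ be the diagonal blocks of the derivative at the origin. The splitting is uniformly continuous. Thus, as $\delta_0\rightarrow0$, the off-diagonal blocks and $f(0)$ tend to zero uniformly, and the bounds on $T^\pm$ hold. Choosing first $r$ and then $\delta_0$ small gives (i).

For (ii), the points whose $\omega$-limit set is $\Lambda$ are dense in $\Lambda$. Choose finitely many of them such that every point of $\Lambda$ is at distance less than $\delta_0$ from one. The forward orbit of each chosen point $p_1$ comes arbitrarily close to $\gamma$. It therefore stays within $\delta_0$ of $\gamma$ on some interval longer than $s_0$, so $\dist(g_{js_0}p_1,\gamma)<\delta_0$ for some $j\geq1$. Every $p$ is linked to one of the chosen points, and (ii) follows.
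\end{proof}

\subsection{Kergin interpolation}\label{ss:kergin}
Let $y_0,\dots,y_k$ be points of a closed ball $B\subset\R^D$, not necessarily distinct, and let $\psi\in C^k(\R^D)$. Define
$$p(x):=\sum_{j=0}^k\int D^j\psi\Bigl(y_0+\sum_{i=1}^jt_i(y_i-y_0)\Bigr)(x-y_0,\dots,x-y_{j-1})\,dt_1\cdots dt_j.$$
The $j$-th integral is taken over $\{t_i\geq0,\ \sum t_i\leq1\}$, and the term $j=0$ is $\psi(y_0)$. By \cite{kergin} and \cite{mm}, the polynomial $p$ agrees with $\psi$ up to order $l-1$ at any point which occurs $l$ times among the $y_i$. Its degree is at most $k$. The formula shows that its coefficients are bounded by $C\|\psi\|_{C^k(B)}$, where $C$ depends only on $k$ and $B$. In Lemma \ref{l:interpolation} we take $k=2N-1$ and list each $x_j$ twice.

\end{document}
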